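\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\band}{band}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}
\title{Gaussian process posteriors in polylogarithmic time per observation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Adding one observation to a Gaussian process regression with $n$ data points costs $O(n^2)$ operations, and scalable methods usually lower this cost by changing the posterior. We show that in fixed dimension no such change is needed. We construct a deterministic data structure that inserts or deletes an observation, and returns the posterior mean, covariance and log marginal likelihood to within $\epsilon$, in worst-case time polylogarithmic in $n/\epsilon$. The design is arbitrary and may depend on earlier answers. The result covers the squared exponential, rational quadratic and all Mat\'ern kernels, as well as non-stationary Mat\'ern kernels whose variance, range and smoothness vary without any regularity. The method bands a summary of the inverse covariance matrix at every scale. We apply it to obtain rate-adaptive hierarchical inference on a data stream, Bayesian optimization with the GP-UCB regret bound in nearly linear total time, and nearly linear time sampling of determinantal point processes. In contrast, under the online matrix-vector conjecture, an additive kernel in the plane requires time $n^{1/2-o(1)}$ per operation.
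\end{abstract}

\section{Introduction}

Gaussian process (GP) priors are a default tool in nonparametric regression, spatial statistics and sequential design, largely because their posteriors have a closed form \cite{RW06}. Consider the model
\begin{equation}\label{eq:model}
Y_i=f(x_i)+\varepsilon_i,\qquad \varepsilon_i\sim\mathcal N(0,\sigma_i^2)\ \text{independent},\qquad i=1,\dots,n,
\end{equation}
with $x_i\in\mathcal X\subset\mathbb R^d$, and give $f$ a centered GP prior with kernel $k$. Write $K=(k(x_i,x_j))_{i,j}$, $D=\diag(\sigma_i^2)$ and $A=K+D$. The posterior mean, the posterior covariance and the log marginal likelihood are
\begin{equation}\label{eq:post}
\begin{gathered}
\mu(x)=k(X,x)^\top A^{-1}Y,\qquad \Sigma(x,x')=k(x,x')-k(X,x)^\top A^{-1}k(X,x'),\\
\ell=-\tfrac12Y^\top A^{-1}Y-\tfrac12\log\det A-\tfrac n2\log 2\pi .
\end{gathered}
\end{equation}
Direct evaluation takes $O(n^3)$ operations. Each further observation, and each posterior variance, then takes $O(n^2)$.

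One remedy is to replace \eqref{eq:post} by a cheaper distribution, using inducing variables \cite{Tit09}, tapering \cite{FGN06} or the Vecchia approximation \cite{Vec88}. The frequentist behaviour of several such methods is now understood \cite{NSZ22,NS25,SZ24}. Our starting point is the work of Kassi, Stankewitz and Szab\'o \cite{KSS26}, who delete the entries of $K$ that belong to distant pairs of points. For the squared exponential kernel and an $\alpha$-smooth truth, they show that about $n^{2\alpha/(2\alpha+d)}$ entries per row preserve the contraction rate and make the Kullback-Leibler error vanish. Their radius depends on $\alpha$, and their construction needs a radial kernel. They leave a data-driven version open. Streaming methods such as \cite{CO02,SMDW21} also use a reduced model, and their cost per observation grows with its size. Exact recursions exist for Markov kernels on the line \cite{HS10}.

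A second remedy is to evaluate \eqref{eq:post} itself by hierarchical linear algebra. Products with a Gaussian kernel matrix can be computed in nearly linear time \cite{GS91}, and maintained under updates \cite{HSW22}, but this does not give access to $A^{-1}$. The running times of fast direct solvers \cite{AFG16,AD14}, and of their updating schemes \cite{MDHY16}, rest on assumptions about numerical ranks. The closest rigorous results that we know are those of \cite{SSO21,SKO21}. They factor, in nearly linear time, the noiseless matrix of the Green's function of an elliptic boundary value problem at a fixed set of homogeneously spread points. We are not aware of a polylogarithmic guarantee for updating the posterior of a Mat\'ern or squared exponential prior on a general design in dimension $d\ge2$.

We prove such a guarantee. All quantities in \eqref{eq:post} can be maintained under insertions and deletions, to any inverse polynomial accuracy, in worst-case time $(\log n)^{O(d)}$ per operation. Nothing is assumed about the design, the responses or the true function, apart from polynomial bounds on their magnitudes. The kernels are Gaussian scale mixtures in which every observation carries its own amplitude at every scale. This freedom covers strongly non-stationary priors, and it also reduces the whole problem to maintaining one determinant. Since the output is the original posterior, there is no radius to tune, and hyperparameters can be learned at the same cost. A conditional lower bound shows that the theorem fails for a kernel as simple as a sum of two squared exponential kernels acting on different coordinates.

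Several ingredients are classical. We use Gaussian sum approximations \cite{BM10}, local Taylor features \cite{GS91}, a fine-to-coarse recursion as in multi-resolution models \cite{Kat17}, and a geometric chain of well-conditioned steps as in \cite{LMP13}. They are tied together by a decay estimate for $A^{-1}$ that holds for every design. Its proof uses the exponential weights of Combes and Thomas \cite{CT73}.

\textbf{Organization}. Section \ref{sec:alg} describes the algorithm and Section \ref{sec:main} states its guarantees and the lower bound. Section \ref{sec:ex} treats specific kernels and applications, and Section \ref{sec:disc} discusses limitations. All proofs are in the Appendices.

\textbf{Notations}. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\preceq$ for the Loewner order and $\|f\|_n^2=n^{-1}\sum_if(x_i)^2$. The dimension $d$ is fixed, and implied constants may depend on it. One parameter $B$ bounds the sample size, the magnitudes of the inputs and the inverse accuracy, and $L=\log B$. We assume that $B$ exceeds a constant depending on $d$. Running times count arithmetic operations, comparisons, integer parts and evaluations of $\exp$ and $\log$; see Remark \ref{rem:bits} for finite precision.

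\section{Algorithms}\label{sec:alg}

We first treat kernels of the following form.

\begin{definition}
A \emph{Gaussian sum} of order $J\le B$ and size $B$ is a kernel
\begin{equation}\label{eq:sum}
k(x,x')=\sum_{j=1}^J a_j(x)a_j(x')\exp\big(-|x-x'|^2/u_j^2\big),
\end{equation}
with scales $B^{-1}\le u_1\le\dots\le u_J\le B$ and real amplitudes satisfying $\sum_ja_j(x)^2\le B$.
\end{definition}

The amplitudes are otherwise arbitrary. They are supplied with each observation, and two observations at the same location may have different ones. Let $K_j$ be the matrix of the $j$-th term. We assume $n\le B$ and $\sigma_i^2\ge1/B$, and we aim to maintain $\log\det A$.

The idea is to add the matrices $K_j$ to $D$ from the finest scale to the coarsest. Suppose that all scales up to $h$ have been added. Up to their amplitudes, the remaining terms are nearly polynomial on cubes of side $h$, so only a few numbers per pair of cubes need to be kept. These numbers are negligible unless the two cubes are close. We therefore band the matrix that contains them, and move on to the next scale.

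\textbf{Schedule}. Split each $K_j$ into $O(L)$ pieces $\omega K_j$. The first weight is $\omega=1/(2B^3)$. Each later weight is half the sum of the previous ones, and the last is reduced so that the total is one. List the pieces in order of increasing $j$, and give a piece of $K_j$ the side length $h$ that is the power of two with $h\le u_j<2h$. Insert $O(L)$ zero pieces so that the side at most doubles from one piece to the next. This gives matrices $G_1,\dots,G_T$ and sides $h_0=h_1\le\dots\le h_T$, where $T=O(JL)$. Put $A_t=D+G_1+\dots+G_t$, so that $A_T=A$. Since $\|K_j\|\le B^2$ and $D\succeq I/B$,
\begin{equation}\label{eq:half}
0\preceq G_t\preceq\tfrac12A_{t-1},\qquad\text{and all scales occurring in $A_t$ are below $2h_t$.}
\end{equation}
The weights and sides do not depend on the data.

\textbf{Features}. Fix an integer $p\ge L$. At step $t$, partition $\mathbb R^d$ into half-open dyadic cubes of side $h_t$. The distance between two cubes is the supremum distance between their centres, divided by $h_t$. A point $x$ in a cube with centre $c$ has local coordinate $z=(x-c)/h_t\in[-\frac12,\frac12]^d$ and features
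\[
a_j(x)z^m,\qquad j\le J,\quad m\in\{0,\dots,p-1\}^d .
\]
Let $P_t$ be the matrix with one block of $Jp^d$ columns for each cube, whose $i$-th row contains the features of $x_i$ in the block of its cube and zeros elsewhere. When the side doubles, the local coordinate becomes $(z+e)/2$ with $e\in\{\pm\frac12\}^d$. The binomial formula then gives $P_t=P_{t-1}R_t$, where $R_t$ links each cube to its parent and has entries in $[-1,1]$. Otherwise we put $R_t=I$.

For $G_t=\omega K_j$ we define a symmetric block matrix $C_t$. Take two cubes at distance at most $p$, with centres $c$ and $c'$. The entry of $C_t$ for the features $(j,m)$ and $(j,m')$ is $\omega$ times the coefficient of $z^mz'^{m'}$ in the Taylor series of
\begin{equation}\label{eq:taylor}
\exp\Big(-u_j^{-2}\sum_{l=1}^d\big(c_l-c_l'+h_t(z_l-z_l')\big)^2\Big).
\end{equation}
All other entries are zero, and $C_t=0$ if $G_t=0$. Then $P_tC_tP_t^\top$ approximates $G_t$. Neither $R_t$ nor $C_t$ depends on the data.

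\textbf{Recursion}. Let $\band$ set to zero all blocks between cubes at distance more than $p^2$. Start from the block diagonal matrix $\widehat M_0=P_0^\top D^{-1}P_0$, and for $t=1,\dots,T$ define
\begin{equation}\label{eq:rec}
\begin{gathered}
N_t=R_t^\top\widehat M_{t-1}R_t,\qquad
\widehat M_t=\band\Big(\sum_{q=0}^{2p}(-N_tC_t)^qN_t\Big),\\
\widehat\Delta_t=\sum_{q=1}^{2p}\frac{(-1)^{q+1}}q\tr\big((N_tC_t)^q\big).
\end{gathered}
\end{equation}
The output is $\sum_i\log\sigma_i^2+\sum_t\widehat\Delta_t$. The matrix $\widehat M_t$ approximates $P_t^\top A_t^{-1}P_t$, and $\widehat\Delta_t$ approximates the increment of the log-determinant at step $t$. Rows and columns of empty cubes vanish and are not stored.

\textbf{Updates}. Inserting or deleting an observation at $x$ changes one diagonal block of $\widehat M_0$. The recursion \eqref{eq:rec} uses only low-degree polynomials in banded matrices. At step $t$ it is therefore enough to recompute the block rows of the cubes within distance $t(4p+1)p^2$ of the cube of $x$, together with their contributions to $\widehat\Delta_t$.

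\section{Main results}\label{sec:main}

\begin{theorem}[Determinant updates]\label{thm:det}
Let $k$ be a Gaussian sum of order $J$ and size $B$. Consider any sequence of insertions and deletions during which at most $B$ observations are present, all with $\sigma_i^2\ge1/B$. For a suitable $p=O(JL^2)$, the output of the algorithm is at all times within $1/B$ of $\log\det(K+D)$. Each insertion or deletion takes $O((JL)^{Cd})$ operations, and $n$ observations occupy $O(n(JL)^{Cd})$ memory, where $C$ is an absolute constant.
\end{theorem}

\noindent The proof is in Appendix \ref{app:main}. The stored matrices depend only on the observations currently present. Errors therefore do not accumulate over time, and the updates may be chosen by an adversary who sees all outputs.

The main difficulty is to justify the banding. The condition number of $A_t$ can be of order $n$ or larger, and for a general banded matrix with such a condition number the inverse need not decay on any useful scale. Proposition \ref{prp:decay} shows that for Gaussian sums the decay length exceeds the largest scale only by a factor of order $\sqrt L$, whatever the design and the amplitudes.

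To reach the usual kernels, we allow uniform approximation.

\begin{definition}
Let $\mathcal X\subset\{|x|\le B\}$. A covariance kernel $k$ on $\mathcal X$ with $k(x,x)\le B$ is \emph{admissible} if for every $c>0$ it is uniformly within $B^{-c}$ of a Gaussian sum of order $O(L^2)$ and size $B^{O(1)}$, whose amplitudes at a point can be computed in $O(L^2)$ operations. The kernel may depend on $B$. The implied constants may depend on $c$, but not on $B$.
\end{definition}

\begin{theorem}[Posterior updates]\label{thm:post}
Let $k$ be admissible. There is a deterministic data structure that holds up to $B$ observations $(x_i,Y_i,\sigma_i^2)$, with arbitrary $x_i\in\mathcal X$, $|Y_i|\le B$ and $1/B\le\sigma_i^2\le B$, and supports the following operations:
\begin{enumerate}
\item[(i)] insert or delete an observation;
\item[(ii)] given $x,x'\in\mathcal X$, return $\mu(x)$ and $\Sigma(x,x')$ to within $1/B$;
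\item[(iii)] return the log marginal likelihood $\ell$ to within $1/B$.
\end{enumerate}
Each operation takes $O(\log^{Cd}B)$ time in the worst case, and $n$ observations occupy $O(n\log^{Cd}B)$ memory, where $C$ is an absolute constant.
\end{theorem}

\noindent For inputs of polynomial magnitude and accuracy $\epsilon$, one takes $B$ polynomial in $n/\epsilon$. A new observation can change the posterior mean everywhere, and the theorem nevertheless updates it after touching only polylogarithmically many numbers. As a by-product, all $n$ leave-one-out predictions are obtained in nearly linear time.

It is natural to ask whether every kernel that is built from Gaussians admits such a structure. Our next result gives a conditional negative answer. We use the online matrix-vector (OMv) conjecture through the following consequence, proved in \cite{HKNS15}. An algorithm on a word RAM is given a Boolean $N\times N$ matrix $M$ and then $N$ pairs $(u,v)$ of Boolean vectors, one at a time. It must decide whether $u^\top Mv\ne0$ before it sees the next pair. Under the conjecture, this cannot be done in total time $O(N^{3-\delta})$ for any $\delta>0$.

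\begin{proposition}[Lower bound for additive kernels]\label{prp:lower}
On $[0,1]^2$, let
\[
k(x,x')=\exp\big(-n^2(x_1-x_1')^2\big)+\exp\big(-n^2(x_2-x_2')^2\big),
\]
and let all noise variances equal $n^3$. Assume the OMv conjecture and let $\delta>0$. No data structure for up to $n$ observations supports insertions, deletions and posterior variance queries of accuracy $n^{-10}$ in amortized time $O(n^{1/2-\delta})$ per operation.
\end{proposition}

\noindent All parameters here are polynomial in $n$, as Theorem \ref{thm:post} permits. Thus the amplitudes and scales in \eqref{eq:sum} may be arbitrary, but the terms cannot be given arbitrary anisotropies. The reduction follows the pattern used for effective resistances in \cite{GHP18}.

\section{Examples}\label{sec:ex}

\subsection{The squared exponential kernel}

The kernel $k_\tau(x,x')=\exp(-|x-x'|^2/\tau^2)$ with $1/B\le\tau\le B$ is a Gaussian sum of order one. Theorem \ref{thm:post} returns the marginal likelihood, so $\tau$ can be learned by running one structure for each candidate value.

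\begin{proposition}[Result for the squared exponential kernel]\label{prp:se}
In model \eqref{eq:model}, let $x_1,\dots,x_n\in[0,1]^d$ be arbitrary deterministic points, let $\sigma_i=1$, and let the true function $f_0$ belong to $C^\alpha([0,1]^d)$ for some $\alpha>0$. Give $f$ the GP prior with kernel $k_\tau$, and give $\tau\in\{2^{-l}:0\le l\le\log_2n\}$ prior mass proportional to $\exp(-\tau^{-d}\log^{d+1}n)$. With probability tending to one, the hierarchical posterior satisfies
\[
\int\|f-f_0\|_n^2\,d\Pi(f\mid Y)\lesssim\Big(\frac{\log^{d+1}n}{n}\Big)^{2\alpha/(2\alpha+d)} .
\]
On the same event, as the observations arrive, the mean and variance of the current hierarchical posterior at any point can be computed to within $1/n$ in $O(\log^{Cd}n)$ time per observation and per query.
\end{proposition}

\noindent Adaptive rates of this form are due to \cite{VZ09}, and the point of the proposition is the cost. The procedure does not use $\alpha$, and it replaces the $n^{2\alpha/(2\alpha+d)}$ stored entries per observation of \cite{KSS26} by polylogarithmically many. This gives the data-driven method asked for there, without a truncation radius to select.

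\subsection{The Mat\'ern kernel and non-stationary variants}

Let $\mathcal M_\nu(y)=2^{1-\nu}y^\nu\mathcal K_\nu(y)/\Gamma(\nu)$, where $\mathcal K_\nu$ is the modified Bessel function of the second kind. Let $s,\theta,\nu$ be functions on $\mathcal X$. Primes denote values at $x'$, and $\bar\nu=(\nu+\nu')/2$, $\bar\theta=(\theta+\theta')/2$. Define
\begin{equation}\label{eq:matern}
k(x,x')=ss'\,\frac{\Gamma(\bar\nu)}{\sqrt{\Gamma(\nu)\Gamma(\nu')}}\,\frac{\theta^{\nu/2}\theta'^{\,\nu'/2}}{\bar\theta^{\,\bar\nu}}\,\mathcal M_{\bar\nu}\big(2\sqrt{\bar\theta}\,|x-x'|\big).
\end{equation}
For constant parameters with $\theta=\nu/(2\tau^2)$, this is the Mat\'ern kernel with variance $s^2$, smoothness $\nu$ and lengthscale $\tau$. In general it is a location-dependent form of the multivariate Mat\'ern models of \cite{GKS10,AGS12}.

\begin{proposition}[Result for the Mat\'ern kernel]\label{prp:matern}
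Fix $0<\nu_-\le\nu_+<\infty$. Let $s,\theta,\nu$ be arbitrary functions with $s^2\le B$, $1/B\le\theta\le B$ and $\nu_-\le\nu\le\nu_+$, and suppose that $s,\theta,\nu$ and $\Gamma(\nu)$ can be evaluated at unit cost. Then the kernel \eqref{eq:matern} is admissible, with constants depending only on $\nu_\pm$. So is the rational quadratic kernel $(1+|x-x'|^2/\theta)^{-\nu}$ for constant $\theta$ and $\nu$ in the same ranges.
\end{proposition}

\noindent The smoothness need not be a half-integer, and the parameter functions may be discontinuous. Changing their values at one design point costs one deletion and one insertion. Since the design is arbitrary, the locations may also be transformed by any fixed map. For example,
\[
\min(x,x')=\sqrt{xx'}\,\mathcal M_{1/2}\big(\tfrac12|\log x-\log x'|\big),
\]
so Theorem \ref{thm:post} covers Brownian motion on $[1/B,B]$. This is the example given in \cite{KSS26} of a kernel for which spatial truncation is unsuitable.

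\subsection{Sequential algorithms}

In the next two applications each step depends on the outcome of the previous one, so a factorization of one fixed matrix would not suffice.

In Bayesian optimization, $f$ is drawn from the GP prior on a finite set $\mathcal A\subset\mathcal X$. In round $t$ the learner picks $x_t\in\mathcal A$ and observes $f(x_t)$ with standard normal noise. Let $\gamma_n$ be the maximum of $\log\det(I+K)$ over all designs of $n$ points from $\mathcal A$.

\begin{corollary}[Bayesian optimization]\label{cor:ucb}
Let $k$ be admissible with $k(x,x)\le1$, let $B\ge(n|\mathcal A|)^2$ with $n\ge2$, and put $\beta=\sqrt{2\log(n^2|\mathcal A|)}$. There is an algorithm with total running time $O((n+|\mathcal A|)\log^{Cd}B)$ that, with probability at least $1-2/n$, achieves
\[
\sum_{t=1}^n\Big(\max_{x\in\mathcal A}f(x)-f(x_t)\Big)\le4\beta\Big(\sqrt{n\gamma_n/\log2}+3\Big).
\]
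\end{corollary}

\noindent Up to a constant, this is the regret bound of GP-UCB \cite{SKKS10}. The algorithm combines Theorem \ref{thm:post} with lazy evaluation, an idea used for GP bandits in \cite{DKB14}. Sketching methods such as \cite{CCL19} have running times polynomial in the effective dimension, which for Mat\'ern kernels can grow like a power of $n$.

The determinantal point process with matrix $K$ gives $S\subset\{1,\dots,n\}$ probability $\det K_S/\det(I+K)$. Such processes are used, among other things, to select inducing points \cite{BRW20}.

\begin{corollary}[Determinantal point processes]\label{cor:dpp}
Let $k$ be admissible and let $x_1,\dots,x_n\in\mathcal X$ be arbitrary, with $n\le B$. A sample from a distribution within total variation distance $1/B$ of this process can be drawn in $O(n\log^{Cd}B)$ time.
\end{corollary}

\noindent Samplers for general matrices \cite{DCV19,ALV22} have an additional polynomial dependence on the size of $S$, which may itself be of order $n$.

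\section{Discussion}\label{sec:disc}

Banding the kernel matrix at a single radius leaves polynomially many neighbours per observation. Banding a summary of its inverse at every scale leaves polylogarithmically many, and it loses nothing statistically, even when the design changes over time.

Our bounds are asymptotic. We have made no attempt to reduce the exponent $Cd$, and we do not claim that the algorithm is competitive as written. In particular, the proof lets the error grow by a power of $B$ at every step, which is probably very pessimistic. Some growth with the dimension is to be expected: when $d$ grows faster than $\log n$, high-accuracy kernel ridge regression needs nearly quadratic time under the strong exponential time hypothesis \cite{BIS17}.

The class of admissible kernels has limits. Our proof does not cover the convolution kernels with spatially varying anisotropy of \cite{PS06}, tensor products of Mat\'ern kernels, or observations of derivatives. In view of Proposition \ref{prp:lower}, it would be interesting to know which of these admit polylogarithmic updates.

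\begin{appendices}

\section{Proofs of the main results}\label{app:main}

\begin{proof}[\normalfont\textbf{Proof of Theorem \ref{thm:det}}]
Assume $L\le p\le B^2$; the final choice of $p$ will satisfy this. In Steps 1--3 we discard the blocks of empty cubes. This does not affect \eqref{eq:rec}, since by induction the corresponding rows and columns of $N_t$ and $\widehat M_t$ vanish. We write $\kappa$ for a power of $B$ whose exponent depends only on $d$ and may grow from line to line.

All matrices now have at most $nJp^d\le\kappa$ rows and columns. The entries of $P_t$, $R_t$ and $C_t$ are bounded by $\sqrt B$, $1$ and $e^{4d}$ respectively, the last by Lemma \ref{lem:taylor}. Hence these matrices have norm at most $\kappa$. Also $\|A_t^{-1}\|\le B$, and any square matrix $E$ of such dimensions satisfies $|\tr E|\le\kappa\|E\|$ and $\|\band E\|\le\kappa\|E\|$. Define the exact quantities
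\[
M_t=P_t^\top A_t^{-1}P_t,\qquad M_t^-=P_t^\top A_{t-1}^{-1}P_t=R_t^\top M_{t-1}R_t,\qquad\Delta_t=\log\det A_t-\log\det A_{t-1}.
\]

\textit{Step 1: one step with exact input.} Put $\widetilde G=P_tC_tP_t^\top$. Lemma \ref{lem:taylor} gives $\|\widetilde G-G_t\|\le\kappa2^{-p}$. Let
\[
V=A_{t-1}^{-1/2}P_t,\qquad S=VC_tV^\top=A_{t-1}^{-1/2}\widetilde GA_{t-1}^{-1/2},\qquad Z=M_t^-C_t=V^\top VC_t .
\]
By \eqref{eq:half}, $\|S\|\le0.6$ as soon as $\kappa2^{-p}\le1$ for a sufficiently large $\kappa$. For $q\ge1$,
\[
Z^q=V^\top S^{q-1}VC_t,\qquad Z^qM_t^-=V^\top S^qV,\qquad\tr Z^q=\tr S^q .
\]
In particular,
\begin{equation}\label{eq:power}
\|Z^q\|\le\kappa\,0.6^q\qquad\text{for all }q\ge0 .
\end{equation}
Summing the geometric and logarithmic series in $S$ gives
\begin{align*}
\sum_{q\ge0}(-Z)^qM_t^-&=P_t^\top(A_{t-1}+\widetilde G)^{-1}P_t,\\
\sum_{q\ge1}\frac{(-1)^{q+1}}q\tr Z^q&=\log\det(A_{t-1}+\widetilde G)-\log\det A_{t-1}.
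\end{align*}
By Lemma \ref{lem:pert}(i), the right-hand sides are within $\kappa2^{-p}$ of $M_t$ and $\Delta_t$. By \eqref{eq:power}, cutting both series at $q=2p$ adds an error of at most $\kappa2^{-p}$.

\textit{Step 2: banding.} The matrix $A_t-D$ is the matrix of a Gaussian sum whose scales are below $2h_t$ and whose diagonal is at most $B$. Points in cubes at distance more than $p^2$ are at least $p^2h_t$ apart. By Proposition \ref{prp:decay}, the corresponding entries of $A_t^{-1}$ are bounded in absolute value by
\[
2B\exp\Big(-\frac{p^2}{2\sqrt{\log(3+6B^3)}}\Big)\le2Be^{-p}.
\]
Therefore $\|M_t-\band M_t\|\le\kappa2^{-p}$.

\textit{Step 3: propagation of errors.} Let $e_t=\|\widehat M_t-M_t\|$, so that $e_0=0$. Both $\|N_t-M_t^-\|$ and $\|N_tC_t-Z\|$ are at most $\kappa e_{t-1}$. By \eqref{eq:power} and Lemma \ref{lem:pert}(ii), if $\kappa e_{t-1}\le1$ for a sufficiently large $\kappa$, then
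\[
\sum_{q\ge0}\|(N_tC_t)^q-Z^q\|\le\kappa e_{t-1}.
\]
Combining this with Steps 1 and 2, we can now fix one value $\kappa\ge\max(B,T)$ such that
\begin{equation}\label{eq:err}
\max\big(e_t,|\widehat\Delta_t-\Delta_t|\big)\le\kappa(e_{t-1}+2^{-p})\qquad\text{whenever the right-hand side is at most }1 .
\end{equation}
Choose $p=\lceil(T+2)\log_2(2\kappa)\rceil=O(JL^2)$. Since $J\le B$ and $B$ is large, $L\le p\le B^2$. Induction gives $e_t+2^{-p}\le(2\kappa)^t2^{-p}$, and the right-hand side of \eqref{eq:err} never exceeds $(2\kappa)^{-2}$. The error of the output is thus at most $T(2\kappa)^{-2}\le1/B$.

\textit{Step 4: the cost of an update.} We again index all matrices by the full grid, so that $R_t$ and $C_t$ are fixed. For each occupied cube $Q$ at step $t$, a balanced search tree stores the block rows of $N_t$ and $\widehat M_t$ at $Q$, and the contribution to $\widehat\Delta_t$ of the $(Q,Q)$ blocks. We also store occupancy counts and the running value of the output.

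The block row of $N_t$ at $Q$ depends only on the rows of $\widehat M_{t-1}$ at the children of $Q$, or at $Q$ itself if the side is unchanged. Passing to parents does not increase distances between cubes. Thus $N_t$ and $C_t$ have no blocks at distance more than $p^2$. Each product in \eqref{eq:rec} has at most $4p+1$ factors. Hence the row of $\widehat M_t$ at $Q$, and the contribution of $Q$ to $\widehat\Delta_t$, depend only on rows of $N_t$ within distance $W=(4p+1)p^2$ of $Q$. They are computed by multiplying a single block row by a banded matrix $O(p)$ times. This takes $O(p\,W^dp^{2d}(Jp^d)^3L)$ operations, including look-ups. The blocks of $R_t$ and $C_t$ are generated when needed from the binomial formula and from \eqref{eq:taylor}, in $(Jp^d)^{O(1)}$ operations each.

An update at $x$ adds or subtracts a rank-one matrix in one diagonal block of $\widehat M_0$. By induction on $t$, only rows within distance $tW$ of the cube of $x$ change at step $t$. We recompute these $O((TW)^d)$ rows for $t=1,\dots,T$ in turn and correct the output. As $T$ and $p$ are $O(JL^2)$, the total cost is $O((JL)^{Cd})$. There are at most $n$ occupied cubes at each step, which gives the memory bound.
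\end{proof}

\begin{proposition}[Decay of the inverse]\label{prp:decay}
Let $K$ be the matrix of a kernel of the form \eqref{eq:sum}, with any number of terms, at arbitrary points $x_1,\dots,x_n\in\mathbb R^d$. Suppose that all scales are at most $u$, that $K_{ii}\le v$ for all $i$, and that $D\succeq\sigma^2I$ is diagonal. Then, with $\Lambda=\log(3+6nv/\sigma^2)$,
\[
\big|(K+D)^{-1}_{ii'}\big|\le\frac2{\sigma^2}\exp\Big(-\frac{|x_i-x_{i'}|}{u\sqrt\Lambda}\Big).
\]
\end{proposition}

\begin{proof}
Take $\vartheta\in\mathbb R^d$ with $|\vartheta|=1/(u\sqrt\Lambda)$ and put $E=\diag(e^{\vartheta\cdot x_i})$. For $\xi\sim\mathcal N(0,2u_j^{-2}I_d)$ we have $\mathbb Ee^{\mathrm i\xi\cdot z}=e^{-|z|^2/u_j^2}$. Completing the square gives
\[
e^{-|z|^2/u_j^2}e^{\vartheta\cdot z}=e^{u_j^2|\vartheta|^2/4}\,\mathbb E\big[e^{\mathrm i\xi\cdot z}e^{-\mathrm i\zeta}\big],\qquad\zeta=\tfrac12u_j^2\,\xi\cdot\vartheta\sim\mathcal N\big(0,\tfrac12u_j^2|\vartheta|^2\big).
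\]
Let $y\in\mathbb R^n$. Setting $z=x_i-x_{i'}$, summing and taking real parts, we obtain
\[
y^\top EK_jE^{-1}y=e^{u_j^2|\vartheta|^2/4}\,\mathbb E\Big[\Big|\sum_iy_ia_j(x_i)e^{\mathrm i\xi\cdot x_i}\Big|^2\cos\zeta\Big].
\]
The cosine is negative only if $|\zeta|>\pi/2$. This has probability at most $2e^{-\pi^2\Lambda/4}\le2e^{-\Lambda}$. The squared modulus is at most $n\sum_iy_i^2a_j(x_i)^2$, and the prefactor is at most $e^{1/4}$. Summing over $j$ gives
\[
y^\top EKE^{-1}y\ge-3nve^{-\Lambda}|y|^2\ge-\tfrac12\sigma^2|y|^2 .
\]
Since $D$ commutes with $E$, we get $y^\top E(K+D)E^{-1}y\ge\frac12\sigma^2|y|^2$. Hence $\|E(K+D)^{-1}E^{-1}\|\le2/\sigma^2$. The $(i,i')$ entry of this matrix is $e^{\vartheta\cdot(x_i-x_{i'})}(K+D)^{-1}_{ii'}$. Choosing $\vartheta$ in the direction of $x_i-x_{i'}$ finishes the proof.
\end{proof}

\begin{remark}[Finite precision]\label{rem:bits}
By \eqref{eq:power} and Lemma \ref{lem:pert}(ii), all powers of $N_tC_t$ have norm $B^{O(1)}$. Rounding the entries of every intermediate matrix to $O(p)$ binary places therefore only adds terms of size $\kappa2^{-p}$ to \eqref{eq:err}. If the contribution of each observation to $\widehat M_0$ is rounded before it is added, a deletion cancels it exactly. Thus $(JL)^{O(1)}$ bits per number suffice.
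\end{remark}

\begin{proof}[\normalfont\textbf{Proof of Theorem \ref{thm:post}}]
For a set $\mathcal S$ of observations, put
\[
\ell_0(\mathcal S)=\log\det A,\qquad\ell_1(\mathcal S)=\log\det(A+YY^\top).
\]
For any constant $c$, both can be maintained to within $B^{-c}$. For $\ell_0$, replace $k$ by a Gaussian sum at uniform distance $B^{-c'}$, with $c'$ large. By Lemma \ref{lem:pert}(i), this changes the log-determinant by $B^{O(1)-c'}$. Then apply Theorem \ref{thm:det} with a sufficiently large power of $B$ in place of $B$. For $\ell_1$, add one more term to the sum, with amplitude $Y_i$ at observation $i$ and scale $B^{c'}$. Its matrix is entrywise within $4B^{4-2c'}$ of $YY^\top$, so the same argument applies. Each update costs $O(L^{Cd})$.

The matrix determinant lemma gives
\[
\Phi(\mathcal S):=Y^\top A^{-1}Y=e^{\ell_1(\mathcal S)-\ell_0(\mathcal S)}-1,
\]
which yields (iii). Write $\mathcal S+(x,y)$ for $\mathcal S$ with an added observation at $x$ that has response $y$ and noise variance one. Taking a Schur complement,
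\[
U(x):=1+\Sigma(x,x)=e^{\ell_0(\mathcal S+(x,0))-\ell_0(\mathcal S)},\qquad
\Phi(\mathcal S+(x,y))=\Phi(\mathcal S)+\frac{(y-\mu(x))^2}{U(x)} .
\]
Moreover, adding $(x',y)$ changes $\mu(x)$ by $\Sigma(x,x')(y-\mu(x'))/U(x')$. It follows that
\begin{align*}
\mu(x)&=\tfrac14U(x)\big[\Phi(\mathcal S+(x,-1))-\Phi(\mathcal S+(x,1))\big],\\
\Sigma(x,x')&=U(x')\big[\mu_{\mathcal S+(x',1)}(x)-\mu_{\mathcal S+(x',0)}(x)\big].
\end{align*}
A query is thus answered by $O(1)$ temporary insertions and deletions. Each answer is a fixed polynomial in $O(1)$ values of $U$ and $1+\Phi$. These values lie in $[1,B^{O(1)}]$ and are computed with relative error $O(B^{-c})$. A sufficiently large absolute constant $c$ gives accuracy $1/B$.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Proposition \ref{prp:lower}}]
Let $n=(N+1)^2$, and identify $(i,j)\in\{0,\dots,N+1\}^2$ with the point $(i,j)/(N+1)$. On this grid, $k$ is within $2e^{-n}$ of the covariance of
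\[
f(i,j)=\alpha_i+\beta_j,\qquad\alpha_i,\beta_j\ \text{independent standard normal}.
\]
By Lemma \ref{lem:pert}(i), the posterior variances in the two models differ by at most $n^{O(1)}e^{-n}$, so we may work with the second.

Given $M$, insert an observation at each $(i,j)$ with $1\le i,j\le N$ and $M_{ij}=1$. Given $(u,v)$, also insert $(i,0)$ whenever $u_i=1$ and $(0,j)$ whenever $v_j=1$. All responses are zero. View the observations as the edges of a bipartite graph on the variables $\alpha_i$ and $\beta_j$. Let $S$ be the sum of its degree and adjacency matrices, so that $\|S\|\le2\sqrt n$. With $\eta=n^{-3}$, the posterior covariance of $(\alpha,\beta)$ is
\[
(I+\eta S)^{-1}=\sum_{q\ge0}(-\eta S)^q .
\]
The vertices $\alpha_0$ and $\beta_0$ are at distance at least three, and they are joined by exactly $u^\top Mv$ paths of length three. Hence their posterior covariance is
\[
-\eta^3u^\top Mv+O(n^2\eta^4)=-n^{-9}u^\top Mv+O(n^{-10}).
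\]
The variables $\alpha_{N+1}$ and $\beta_{N+1}$ are never observed. Writing $V_{i,j}$ for the posterior variance of $f(i,j)$, the same covariance therefore equals $\frac12(V_{0,0}-V_{0,N+1}-V_{N+1,0}+2)$. For large $N$, three queries decide whether $u^\top Mv\ne0$. We then delete the observations inserted for $(u,v)$.

All $N$ pairs are processed with $O(N^2)$ operations on at most $n$ observations. An amortized cost of $O(n^{1/2-\delta})$ would give total time $O(N^{3-2\delta})$, contradicting the conjecture.
\end{proof}

\section{Proofs for the Examples}

\begin{proof}[\normalfont\textbf{Proof of Proposition \ref{prp:se}}]
For each $\tau$ in the grid, let $K$ be the kernel matrix and $\mathbf f_0=(f_0(x_i))_i$. Put
\[
H=K(I+K)^{-1},\quad b_\tau=\mathbf f_0^\top(I-H)\mathbf f_0,\quad\gamma_\tau=\log\det(I+K),\quad N_\tau=\tau^{-d}\log^{d+1}n .
\]
By Lemma \ref{lem:taylor} with $h=\tau$ and $p=O(\log n)$, the matrix $K$ is within $1/n$ in operator norm of a matrix of rank $O(\tau^{-d}\log^dn)$. Since $\|K\|\le n$, Weyl's inequality gives $\tr H\le\gamma_\tau\lesssim N_\tau$.

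The posterior weight of $\tau$ is proportional to $e^{-F_\tau}$, where
\[
F_\tau=\tfrac12b_\tau+\mathbf f_0^\top(I-H)\varepsilon+\tfrac12(\gamma_\tau-\varepsilon^\top H\varepsilon)+N_\tau .
\]
The second term is centered normal with variance at most $b_\tau$. We use the normal tail bound, the chi-square bound of \cite[Lemma 1]{LM00} and a union bound over $\tau$. With probability tending to one, for all $\tau$,
\[
|\mathbf f_0^\top(I-H)\varepsilon|\le\tfrac14b_\tau+O(\log n),\qquad
\varepsilon^\top H\varepsilon\le\tr H+2\sqrt{\tr H\,\log n}+2\log n .
\]
As $N_\tau\ge\log^2n$, on this event $F_\tau\asymp b_\tau+N_\tau$ for large $n$. Given $\tau$, the posterior expectation of $n\|f-f_0\|_n^2$ is
\[
|HY-\mathbf f_0|^2+\tr H\le2b_\tau+2\varepsilon^\top H\varepsilon+\tr H\lesssim F_\tau .
\]
The average of $F_\tau$ under weights proportional to $e^{-F_\tau}$ exceeds $\min_\tau F_\tau$ by at most the logarithm of the number of grid points.

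It remains to bound this minimum. Let $\mathbb H_\tau$ be the reproducing kernel Hilbert space of $k_\tau$. Then $b_\tau=\min_{g\in\mathbb H_\tau}(n\|g-f_0\|_n^2+\|g\|_{\mathbb H_\tau}^2)$. By \cite[Lemma 4.3]{VZ09}, for all small $\tau$ there is $g\in\mathbb H_\tau$ with $\|g-f_0\|_\infty\lesssim\tau^\alpha$ and $\|g\|_{\mathbb H_\tau}^2\lesssim\tau^{-d}$. Hence $F_\tau\lesssim n\tau^{2\alpha}+N_\tau$. Taking $\tau\asymp(n^{-1}\log^{d+1}n)^{1/(2\alpha+d)}$ gives the rate.

Finally, $\max_i|Y_i|\le n$ with probability tending to one. Run the structure of Theorem \ref{thm:post} for each of the $O(\log n)$ values of $\tau$, with $B$ a large power of $n$. The mixture weights are then known with relative error $O(1/B)$. The component means and variances are known to within $1/B$, and they are bounded by a fixed power of $n$. This determines the mean and variance of the mixture to within $1/n$.
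\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Proposition \ref{prp:matern}}]
Put
\[
a(x,v)=s\,\Gamma(\nu)^{-1/2}(\theta e^v)^{\nu/2}\exp(-\theta e^v/2),\qquad
F(v)=a(x,v)\,a(x',v)\exp\big(-|x-x'|^2e^{-v}\big).
\]
The identity $\int_0^\infty w^{\nu-1}e^{-w-b/w}\,dw=\Gamma(\nu)\mathcal M_\nu(2\sqrt b)$, with $w=\bar\theta e^v$, shows that $k(x,x')=\int_{\mathbb R}F(v)\,dv$. In particular $k$ is a covariance kernel, with $k(x,x)=s(x)^2$.

The function $F$ is entire. For $|y|\le\pi/3$ we have $\cos y\ge\frac12$, so
\[
|F(v+\mathrm iy)|\le\frac{|ss'|}{\sqrt{\Gamma(\nu)\Gamma(\nu')}}(\theta e^v)^{\nu/2}(\theta'e^v)^{\nu'/2}\exp\big(-(\theta+\theta')e^v/4\big).
\]
Thus $F$ tends to zero uniformly in this strip, and the Cauchy-Schwarz inequality gives $\int|F(v+\mathrm iy)|\,dv\le2^{\nu_+}B$. By the error bound for the trapezoidal rule on the real line \cite[Theorem 5.1]{TW14},
\[
\Big|k(x,x')-\eta\sum_{j\in\mathbb Z}F(j\eta)\Big|\le\frac{2^{\nu_++1}B}{e^{2\pi^2/(3\eta)}-1}.
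\]
This is at most $B^{-c}/2$ for a step size $\eta\asymp1/L$. Next, $|F(v)|\lesssim B(Be^v)^{\nu_-}$ for $v\le-L$, and $|F(v)|\lesssim B\exp(-e^v/(2B))$ for all $v$. The terms with $|j\eta|>C'L$ therefore contribute at most $B^{-c}/2$ if $C'$ is large. What remains is a Gaussian sum of order $O(L^2)$, with scales $e^{j\eta/2}$ and amplitudes $\sqrt\eta\,a(x,j\eta)$. The squares of the amplitudes sum to at most $k(x,x)+1$, so the size is $B^{O(1)}$.

The rational quadratic kernel equals $\int a(x,-v)^2\exp(-|x-x'|^2e^{-v})\,dv$ with $s=1$, by the Gamma integral. The same estimates apply with $v$ replaced by $-v$.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Corollary \ref{cor:ucb}}]
Let $\mu_t$ and $s_t^2$ be the posterior mean and variance after $t$ rounds. Under any selection rule, the conditional law of $f(x)$ given the past is $\mathcal N(\mu_t(x),s_t(x)^2)$. With probability at least $1-1/n$, therefore, $|f(x)-\mu_t(x)|\le\beta s_t(x)$ for all $x\in\mathcal A$ and $t<n$. With probability at least $1-1/n$, all noise variables are bounded by $n$. We work on both events, so that all responses are bounded by $\beta+n\le B^2$.

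Theorem \ref{thm:post}, applied with $B^2$, provides $\tilde\mu_t(x)$ and $\tilde s_t(x)$ with $|\tilde\mu_t-\mu_t|\le1/n$ and $s_t+1/n\le\tilde s_t\le s_t+3/n$. Hence $|f-\tilde\mu_t|\le\beta\tilde s_t$ on $\mathcal A$.

For each $x$ store $U(x)=\tilde\mu(x)+\beta\tilde s(x)$ and $S(x)=\tilde s(x)$, as computed at the last refresh of $x$. All points are refreshed once at the start, and they are kept in a heap ordered by $U$. At all times,
\[
f(x)\le U(x)\le f(x)+2\beta S(x).
\]
In round $t$, take a point $x$ with maximal $U(x)$. If $\tilde s_{t-1}(x)\ge S(x)/2$, play $x_t=x$ and insert the observation. Otherwise refresh $x$ and repeat. Each refresh at least halves $S(x)\in[1/n,4]$, so the total number of operations is $O(n+|\mathcal A|\log n)$.

The regret in round $t$ is at most $U(x_t)-f(x_t)\le4\beta\tilde s_{t-1}(x_t)$. Since $s_{t-1}\le1$,
\[
\sum_{t\le n}s_{t-1}(x_t)^2\le\frac1{\log2}\sum_{t\le n}\log\big(1+s_{t-1}(x_t)^2\big)\le\frac{\gamma_n}{\log2}.
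\]
The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Corollary \ref{cor:dpp}}]
Let $\delta=1/(2B^2)$ and $K'=K+\delta I$. For every $S$ we have $\det K'_S\ge\det K_S$, and $\det(I+K')\le(1+\delta)^n\det(I+K)$. The processes with matrices $K$ and $K'$ are therefore within $n\delta\le1/(2B)$ in total variation.

We sample the second process one index at a time, as in \cite{Pou20}. Let $S$ be the set of accepted indices and $U$ the set of undecided ones. By multilinearity of the determinant,
\[
Z(S,U):=\sum_{S\subset S'\subset S\cup U}\det K'_{S'}=\det\big(K_{S\cup U}+D\big),
\]
where $D_{ii}=\delta$ on $S$ and $D_{ii}=1+\delta$ on $U$. The conditional probability of rejecting $i\in U$ is $Z(S,U\setminus\{i\})/Z(S,U)$. We maintain $\log Z$ as we maintained $\ell_0$ in the proof of Theorem \ref{thm:post}. Deleting $i$ reveals this probability to within $1/(2B^2)$. If $i$ is accepted, we insert it again with noise variance $\delta$. This uses $O(n)$ updates and adds at most $1/(2B)$ to the total variation distance.
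\end{proof}

\section{Auxiliary results}

\begin{lemma}[Taylor features]\label{lem:taylor}
Let $h\le u<2h$ and $p\ge3$. Let $x=c+hz$ and $x'=c'+hz'$ lie in dyadic cubes of side $h$ with centres $c$ and $c'$. The Taylor coefficients of \eqref{eq:taylor}, with $h_t=h$ and $u_j=u$, are bounded by $e^{4d}$. Keeping the terms of degree less than $p$ in each variable approximates $\exp(-|x-x'|^2/u^2)$ to within $O(2^{-p})$. If the cubes are at distance more than $p$, then $\exp(-|x-x'|^2/u^2)\le2^{-p}$.
\end{lemma}

\begin{proof}
For complex $z_l,z_l'$ of modulus at most one, the imaginary part of $(c_l-c_l'+h(z_l-z_l'))/u$ has modulus at most $2$. So \eqref{eq:taylor} is bounded by $e^{4d}$ on the unit polydisc, and Cauchy's estimate bounds the coefficients. For $|z_l|,|z_l'|\le\frac12$, the omitted terms sum to at most $2d\,e^{4d}4^d\,2^{-p}$. In the last case $|x-x'|\ge ph>pu/2$, and $e^{-p^2/4}\le2^{-p}$.
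\end{proof}

\begin{lemma}[Perturbation bounds]\label{lem:pert}
(i) Let $A\succeq aI$ be an $n\times n$ matrix with $a>0$, and let $E$ be symmetric with $\|E\|\le a/2$. Then
\[
|\log\det(A+E)-\log\det A|\le2n\|E\|/a,\qquad\|(A+E)^{-1}-A^{-1}\|\le2\|E\|/a^2 .
\]
(ii) Let $Z$ and $E$ be square matrices with $\|Z^q\|\le\kappa\,0.6^q$ for all $q\ge0$ and $\kappa\|E\|\le0.1$. Then $\sum_{q\ge0}\|(Z+E)^q-Z^q\|\le12\kappa^2\|E\|$.
\end{lemma}

\begin{proof}
(i) The eigenvalues of $A^{-1/2}EA^{-1/2}$ have modulus at most $\|E\|/a\le\frac12$, and $|\log(1+y)|\le2|y|$ in this range. The second bound follows from the resolvent identity.

(ii) The expansion of $(Z+E)^q$ has $\binom ql$ words with $l$ factors $E$, each of norm at most $\kappa^{l+1}0.6^{q-l}\|E\|^l$. Hence
\[
\|(Z+E)^q-Z^q\|\le\kappa\big[(0.6+\kappa\|E\|)^q-0.6^q\big]\le\kappa^2\|E\|\,q\,0.7^{q-1},
\]
and $\sum_qq\,0.7^{q-1}<12$.
\end{proof}

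\end{appendices}

\begin{thebibliography}{SMDW21}\small
\bibitem[AD14]{AD14} S. Ambikasaran and E. Darve. The inverse fast multipole method. arXiv:1407.1572, 2014.
\bibitem[AFG+16]{AFG16} S. Ambikasaran, D. Foreman-Mackey, L. Greengard, D. W. Hogg and M. O'Neil. Fast direct methods for Gaussian processes. \emph{IEEE Trans. Pattern Anal. Mach. Intell.} 38, 2016.
\bibitem[AGS12]{AGS12} T. V. Apanasovich, M. G. Genton and Y. Sun. A valid Mat\'ern class of cross-covariance functions for multivariate random fields with any number of components. \emph{J. Amer. Statist. Assoc.} 107, 2012.
\bibitem[ALV22]{ALV22} N. Anari, Y. P. Liu and T.-D. Vuong. Optimal sublinear sampling of spanning trees and determinantal point processes via average-case entropic independence. FOCS, 2022.
\bibitem[BIS17]{BIS17} A. Backurs, P. Indyk and L. Schmidt. On the fine-grained complexity of empirical risk minimization: kernel methods and neural networks. NeurIPS, 2017.
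\bibitem[BM10]{BM10} G. Beylkin and L. Monz\'on. Approximation by exponential sums revisited. \emph{Appl. Comput. Harmon. Anal.} 28, 2010.
\bibitem[BRW20]{BRW20} D. R. Burt, C. E. Rasmussen and M. van der Wilk. Convergence of sparse variational inference in Gaussian processes regression. \emph{J. Mach. Learn. Res.} 21, 2020.
\bibitem[CCL+19]{CCL19} D. Calandriello, L. Carratino, A. Lazaric, M. Valko and L. Rosasco. Gaussian process optimization with adaptive sketching: scalable and no regret. COLT, 2019.
\bibitem[CO02]{CO02} L. Csat\'o and M. Opper. Sparse on-line Gaussian processes. \emph{Neural Comput.} 14, 2002.
\bibitem[CT73]{CT73} J. M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.
\bibitem[DCV19]{DCV19} M. Derezi\'nski, D. Calandriello and M. Valko. Exact sampling of determinantal point processes with sublinear time preprocessing. NeurIPS, 2019.
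\bibitem[DKB14]{DKB14} T. Desautels, A. Krause and J. W. Burdick. Parallelizing exploration-exploitation tradeoffs in Gaussian process bandit optimization. \emph{J. Mach. Learn. Res.} 15, 2014.
\bibitem[FGN06]{FGN06} R. Furrer, M. G. Genton and D. Nychka. Covariance tapering for interpolation of large spatial datasets. \emph{J. Comput. Graph. Statist.} 15, 2006.
\bibitem[GHP18]{GHP18} G. Goranci, M. Henzinger and P. Peng. Dynamic effective resistances and approximate Schur complement on separable graphs. ESA, 2018.
\bibitem[GKS10]{GKS10} T. Gneiting, W. Kleiber and M. Schlather. Mat\'ern cross-covariance functions for multivariate random fields. \emph{J. Amer. Statist. Assoc.} 105, 2010.
\bibitem[GS91]{GS91} L. Greengard and J. Strain. The fast Gauss transform. \emph{SIAM J. Sci. Stat. Comput.} 12, 1991.
\bibitem[HKNS15]{HKNS15} M. Henzinger, S. Krinninger, D. Nanongkai and T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC, 2015.
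\bibitem[HS10]{HS10} J. Hartikainen and S. S\"arkk\"a. Kalman filtering and smoothing solutions to temporal Gaussian process regression models. IEEE MLSP, 2010.
\bibitem[HSW+22]{HSW22} B. Huang, Z. Song, O. Weinstein, J. Yin, H. Zhang and R. Zhang. A dynamic low-rank fast Gaussian transform. arXiv:2202.12329, 2022.
\bibitem[Kat17]{Kat17} M. Katzfuss. A multi-resolution approximation for massive spatial datasets. \emph{J. Amer. Statist. Assoc.} 112, 2017.
\bibitem[KSS26]{KSS26} O. Kassi, B. Stankewitz and B. Szab\'o. Posterior contraction rates for banded approximations of Gaussian processes. arXiv:2611.16482, 2026.
\bibitem[LM00]{LM00} B. Laurent and P. Massart. Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28, 2000.
\bibitem[LMP13]{LMP13} M. Li, G. L. Miller and R. Peng. Iterative row sampling. FOCS, 2013.
\bibitem[MDHY16]{MDHY16} V. Minden, A. Damle, K. L. Ho and L. Ying. A technique for updating hierarchical skeletonization-based factorizations of integral operators. \emph{Multiscale Model. Simul.} 14, 2016.
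\bibitem[NS25]{NS25} D. Nieman and B. Szab\'o. Adaptive sparse variational approximations for Gaussian process regression. arXiv:2504.03321, 2025.
\bibitem[NSZ22]{NSZ22} D. Nieman, B. Szab\'o and H. van Zanten. Contraction rates for sparse variational approximations in Gaussian process regression. \emph{J. Mach. Learn. Res.} 23, 2022.
\bibitem[Pou20]{Pou20} J. Poulson. High-performance sampling of generic determinantal point processes. \emph{Philos. Trans. Roy. Soc. A} 378, 2020.
\bibitem[PS06]{PS06} C. J. Paciorek and M. J. Schervish. Spatial modelling using a new class of nonstationary covariance functions. \emph{Environmetrics} 17, 2006.
\bibitem[RW06]{RW06} C. E. Rasmussen and C. K. I. Williams. \emph{Gaussian Processes for Machine Learning}. MIT Press, 2006.
\bibitem[SKKS10]{SKKS10} N. Srinivas, A. Krause, S. Kakade and M. Seeger. Gaussian process optimization in the bandit setting: no regret and experimental design. ICML, 2010.
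\bibitem[SKO21]{SKO21} F. Sch\"afer, M. Katzfuss and H. Owhadi. Sparse Cholesky factorization by Kullback-Leibler minimization. \emph{SIAM J. Sci. Comput.} 43, 2021.
\bibitem[SMDW21]{SMDW21} S. Stanton, W. Maddox, I. Delbridge and A. G. Wilson. Kernel interpolation for scalable online Gaussian processes. AISTATS, 2021.
\bibitem[SSO21]{SSO21} F. Sch\"afer, T. J. Sullivan and H. Owhadi. Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. \emph{Multiscale Model. Simul.} 19, 2021.
\bibitem[SZ24]{SZ24} B. Szab\'o and Y. Zhu. Vecchia Gaussian processes: on probabilistic and statistical properties. arXiv:2410.10649, 2024.
\bibitem[Tit09]{Tit09} M. Titsias. Variational learning of inducing variables in sparse Gaussian processes. AISTATS, 2009.
\bibitem[TW14]{TW14} L. N. Trefethen and J. A. C. Weideman. The exponentially convergent trapezoidal rule. \emph{SIAM Rev.} 56, 2014.
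\bibitem[Vec88]{Vec88} A. V. Vecchia. Estimation and model identification for continuous spatial processes. \emph{J. Roy. Statist. Soc. B} 50, 1988.
\bibitem[VZ09]{VZ09} A. W. van der Vaart and J. H. van Zanten. Adaptive Bayesian estimation using a Gaussian random field with inverse Gamma bandwidth. \emph{Ann. Statist.} 37, 2009.
\end{thebibliography}

\end{document}
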